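\documentclass[notitlepage,11pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\cH{\mathcal{H}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cJ{\mathcal{J}}
\def\proof{\noindent{\textbf{Proof. }}}
\def\qed{\hfill {$\square$}\goodbreak \medskip}

\begin{document}

\title{The sharp H\"older exponent\\ for autonomous elliptic equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize We prove that solutions to autonomous Beltrami equations and to planar
Leray-Lions equations with ellipticity constant $K$ are of class $C^{1,\frac{3}{2K+1}}$. The exponent is optimal for every $K>1$. For linear equations in nondivergence form we show that the optimal exponent is $3/K+O(K^{-2})$ as $K\to\infty$.
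\end{abstract}

\section{Introduction}

Since the work of Morrey \cite{Mor} and Nirenberg \cite{Nir}, the regularity of elliptic equations in two variables has been studied through quasiregular maps. These maps are H\"older continuous with exponent $1/K$, where $K$ is the distortion, and no better in general; see the monograph \cite{AIM}. When the map is a derivative of a solution, it satisfies a compatibility condition which that theory does not use, and the best exponent has to be found by other means.

Fix $K>1$ and put $k=\frac{K-1}{K+1}$. We consider solutions $f\in W^{1,2}_{\rm loc}(\Omega,\C)$, on an open set $\Omega\subset\C$, to the autonomous Beltrami equation
\begin{equation}\label{eq:B}
f_{\bar z}=\cH(f_z),\qquad\textrm{where}\quad |\cH(w_1)-\cH(w_2)|\le k|w_1-w_2|\quad\textrm{for all }w_1,w_2\in\C.
\end{equation}
The problem is to find the largest $\alpha$ such that all solutions to all such equations belong to $C^{1,\alpha}_{\rm loc}$.

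The directional derivatives of $f$ are $K$-quasiregular, so $\alpha\ge 1/K$. Astala, Clop, Faraco, J\"a\"askel\"ainen and Koski gave in \cite{A1} an example showing that $\alpha$ cannot exceed
$$
\alpha_K:=\frac{3}{2K+1}.
$$
In \cite{A2} the same authors proved that $1/K$ is not optimal. They obtained an explicit exponent between $1/K$ and $\alpha_K$, and the sharp value was left open. To our knowledge theirs is the best previous result. Our main theorem closes the gap, endpoint included. We write $B_R$ for a disc of radius $R$ and $[\,\cdot\,]_{\alpha,B}$ for the H\"older seminorm on $B$.

\begin{thm}\label{T:main}
Let $K>1$. Then the following facts hold.
\begin{itemize}
\item[\textbf{(i)}] Every solution to (\ref{eq:B}) belongs to $C^{1,\alpha_K}_{\rm loc}(\Omega)$. There is $C=C(K)$ such that, for every disc $B_R\Subset\Omega$ and every constant matrix $\xi$,
\begin{equation}\label{eq:est}
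[Df]_{\alpha_K,B_{R/2}}\le C R^{-1-\alpha_K}\|Df-\xi\|_{L^2(B_R)}.
\end{equation}
\item[\textbf{(ii)}] The exponent $\alpha_K$ cannot be replaced by a larger one.
\end{itemize}
\end{thm}

Part (ii) is the example of \cite{A1}; the new statement is (i). The theorem has an equivalent form for the Leray-Lions equation ${\rm div}\,\A(\nabla u)=0$, where $\A\colon\R^2\to\R^2$ satisfies
\begin{equation}\label{eq:LL}
|\xi-\eta|^2+|\A(\xi)-\A(\eta)|^2\le\Big(K+\frac1K\Big)\big\langle\xi-\eta,\A(\xi)-\A(\eta)\big\rangle
\end{equation}
for all $\xi,\eta\in\R^2$. The correspondence between the two classes of equations is taken from \cite{A2}.

\begin{thm}\label{T:LL}
Assume (\ref{eq:LL}). Every weak solution $u\in W^{1,2}_{\rm loc}(\Omega)$ to ${\rm div}\,\A(\nabla u)=0$ belongs to $C^{1,\alpha_K}_{\rm loc}(\Omega)$ and satisfies (\ref{eq:est}) with $\nabla u$ in place of $Df$. The exponent is optimal.
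\end{thm}

Every Lipschitz and strongly monotone field satisfies (\ref{eq:LL}) for some $K$. For $K=2$, for instance, the classical exponent is $1/2$ and the sharp one is $3/5$. Theorem \ref{T:LL} applies to minimizers of $\int F(\nabla u)\,dx$ when $K^{-1}I\le D^2F\le KI$, but we do not claim optimality within this smaller class.

We record two consequences. The first one enlarges the range of the Schauder estimates of \cite{A1}, \cite{A2}. By Theorem \ref{T:LL} it fails for $\sigma>\alpha_K$. The second one is a Liouville theorem, and the example in Theorem \ref{T:main} shows that its growth condition is sharp.

\begin{cor}\label{C:Sch}
Let $0<\sigma<\alpha_K$. Assume that $\A(x,\cdot)$ satisfies (\ref{eq:LL}) for every $x\in\Omega$, and that $|\A(x,\xi)-\A(y,\xi)|\le M|x-y|^\sigma(1+|\xi|)$. Then every weak solution $u\in W^{1,2}_{\rm loc}(\Omega)$ to ${\rm div}\,\A(x,\nabla u)=0$ belongs to $C^{1,\sigma}_{\rm loc}(\Omega)$.
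\end{cor}

\begin{cor}\label{C:Liou}
A solution to (\ref{eq:B}) in $\C$ such that $f(z)=o(|z|^{1+\alpha_K})$ as $z\to\infty$ is affine.
\end{cor}

The same method applies to linear equations with measurable coefficients,
\begin{equation}\label{eq:ND}
{\rm tr}\big(a(x)D^2u\big)=0,\qquad a=a^T,\quad I\le a(x)\le KI.
\end{equation}
Here too the classical exponent for $\nabla u$ is $1/K$. Baernstein and Kovalev \cite{BK} raised it to a value that behaves like $\frac{\sqrt{33}-3}{2K}\approx 1.37/K$ for large $K$, and they proposed a conjecture for the best one.

\begin{thm}\label{T:ND}
Let $K>1$ and let $\beta_K$ be the only root in $(0,1)$ of
\begin{equation}\label{eq:beta}
\frac{(3-2\beta-\beta^2)^2}{\beta\,(3+6\beta-\beta^2)}=\frac{(K-1)^2}{K}.
\end{equation}
Every solution $u\in W^{2,2}_{\rm loc}(\Omega)$ to (\ref{eq:ND}) belongs to $C^{1,\beta_K}_{\rm loc}(\Omega)$. As $K\to\infty$, both $\beta_K$ and the optimal exponent for (\ref{eq:ND}) are equal to $3/K+O(K^{-2})$.
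\end{thm}

This theorem is only asymptotically sharp. It does not decide the conjecture in \cite{BK} for a fixed $K$.

Our approach comes from the paper \cite{CM} by Caldiroli and Musina on weighted inequalities between $\Delta u$ and $\nabla u$. They use the Emden-Fowler transform to move a dilation invariant quadratic form to a cylinder, and split it along the eigenspaces of the cross section. The best constant is then read off from one dimensional inequalities, which are saturated at zero frequency. We do the same with a quadratic form in $D^2f$ that is nonnegative on solutions.

Fourier expansions on circles, combined with Morrey's Dirichlet growth argument, already appear in \cite{BK} and \cite{A2}, and estimates with power weights for (\ref{eq:ND}) go back to Cordes \cite{Cor}. Two points are new here. One is the choice of the form in Lemma \ref{L:point}, which vanishes identically on the example of \cite{A1}. The other is a correction of Morrey's energy by terms in $f$ itself, which leads to an exact monotonicity formula.

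\section{Proofs}

Besides Parseval's identity and integration by parts, we need Morrey's Dirichlet growth theorem \cite[Ch.~III]{Gia}. It states that if $\int_{B_r(z_0)}|Dw|^2\le M^2r^{2\alpha}$ for all $z_0\in B_{3/4}$ and $r\le 1/8$, where $0<\alpha<1$, then $[w]_{\alpha,B_{1/2}}\le C(\alpha)M$.

Let $f\in W^{2,2}(B_1,\C)$, where $B_1$ is centered at the origin. Then $f$ is continuous. Its Emden-Fowler transform $g$ is defined on the half cylinder $(-\infty,0)\times\mathbb S^1$ by
$$
f(z)=r\,g(t,\theta),\qquad z=re^{i\theta},\quad t=\log r.
$$
Up to the sign of $t$, this is the transform in \cite{CM} for the plane with no weight. We write
$$
g(t,\theta)=\sum_{j\in\Z}g_j(t)e^{ij\theta},\qquad m_j=j^2-1.
$$
In the polar frame, the radial, mixed and angular entries of $rD^2f$ are
\begin{equation}\label{eq:hess}
g_{tt}+g_t,\qquad g_{t\theta},\qquad g_{\theta\theta}+g+g_t.
\end{equation}
Their Fourier coefficients are $g_j''+g_j'$, $ijg_j'$ and $g_j'-m_jg_j$. Recall also that $dx=r^2dt\,d\theta$.

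\subsection{Notation and auxiliary lemmas}

We put $\langle a,b\rangle={\rm Re}(a\bar b)$ for $a,b\in\C$, and we denote by $C$ positive constants that depend only on $K$, unless otherwise stated. We abbreviate $\kappa=1/K=\frac{1-k}{1+k}$ and $\alpha=\alpha_K$, so that
\begin{equation}\label{eq:alpha}
(2+\kappa)\alpha=3\kappa,\qquad \kappa<\alpha<\min\Big\{1,\frac{3\kappa}2\Big\}.
\end{equation}

\begin{lem}\label{L:norm}
Let $f\in W^{2,2}(B_1,\C)$ with $f(0)=0$, and set $N_j=|g_j''|^2+(1+j^2)|g_j'|^2+m_j^2|g_j|^2$. Then
$$
\sum_{j\in\Z}\int_{-\infty}^0N_j\,dt\le C\int_{B_1}|D^2f|^2dx.
$$
\end{lem}

\proof
If $j\neq0$, then $N_j\le C(|g_j''+g_j'|^2+j^2|g_j'|^2+|g_j'-m_jg_j|^2)$. For $j=0$ put $q=g_0'+g_0=g_0'-m_0g_0$. The function $e^tg_0(t)$ is the mean of $f$ on $\partial B_r$, so it tends to $0$ as $t\to-\infty$. Hence $g_0(t)=\int_{-\infty}^te^{s-t}q(s)\,ds$, and $\|g_0\|_2\le\|q\|_2$ on $(-\infty,0)$. It follows that $\|g_0'\|_2\le2\|q\|_2$ and $\|g_0''\|_2\le\|g_0''+g_0'\|_2+2\|q\|_2$. We conclude by (\ref{eq:hess}) and Parseval's identity.
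\qed

Now put $P=f_z$ and $Q=f_{\bar z}$. The equation will be used only through the inequality
\begin{equation}\label{eq:dir}
|\partial_eQ|\le k|\partial_eP|\quad\textrm{for every direction }e.
\end{equation}

\begin{lem}\label{L:point}
Let $f\in W^{2,2}(B_1,\C)$ satisfy (\ref{eq:dir}) almost everywhere. Put $\nu=e^{-2i\theta}$ and
$$
X=kP_\theta+\nu Q_\theta,\qquad Y=kP_\theta-\nu Q_\theta,\qquad Z=kP_t+\nu Q_t.
$$
Then, almost everywhere,
$$
r|D^2f|\le C|P_\theta|\qquad\textrm{and}\qquad\langle Z-iY,-iX\rangle\ge0.
$$
\end{lem}

\proof
Fix a point where (\ref{eq:dir}) holds and $Q_z=P_{\bar z}$. There is a real linear map $T\colon\C\to\C$ with $DQ=T\,DP$ and $\|T\|\le k$: it is determined on the range of $DP$, and we let it vanish on the orthogonal complement. Write $T\zeta=a\zeta+b\bar\zeta$, so that $|a|+|b|\le k$. From
$$
P_{\bar z}=Q_z=aP_z+b\,\overline{P_{\bar z}}
$$
we get $|P_{\bar z}|\le\frac{|a|}{1-|b|}|P_z|\le k|P_z|$. Thus $\det DP\ge0$ and $\|DP\|\le K|P_\theta|/r$. Since $\|DQ\|\le k\|DP\|$, the first inequality follows.

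Next, $\langle -iY,-iX\rangle=k^2|P_\theta|^2-|Q_\theta|^2\ge0$ by (\ref{eq:dir}). Consider the real linear map $S=kI+\nu T$. Since $\|\nu T\|\le k$, it has no negative eigenvalue, and therefore $\det S\ge0$. As $Z=SP_t$ and $X=SP_\theta$, we have
$$
\langle Z,-iX\rangle={\rm Im}(\bar ZX)=r^2\det S\,\det DP\ge0.
$$
Adding the two inequalities gives the second claim.
\qed

For $j\in\Z$ we introduce the coefficients
$$
w_j=j^2+2j\kappa+1,\qquad
c_j=\begin{cases}\alpha(j+\kappa)(2j\kappa-\alpha)&\textrm{if $j=0$ or $j\ge2$,}\\ 0&\textrm{otherwise,}\end{cases}
$$
and the quadratic expressions
\begin{align*}
\cD_j&=\kappa w_j|g_j'|^2+\kappa m_j^2|g_j|^2,\\
\cE_j&=\frac{j+\kappa}2|g_j'|^2-\kappa m_j\langle g_j',g_j\rangle+\frac{m_j}2(j+\kappa+2j\kappa^2)|g_j|^2,\\
\cG_j&=\cE_j-c_j|g_j|^2.
\end{align*}
Notice that $w_j\ge(1-\kappa)(1+j^2)$ and $w_j\ge(j+\kappa)^2$. Differentiating $\cE_j$ one finds
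\begin{equation}\label{eq:id}
\big\langle g_j''-2j\kappa g_j'+m_jg_j,\ (j+\kappa)g_j'-\kappa m_jg_j\big\rangle=\cE_j'-\cD_j.
\end{equation}
The value of $\alpha$ is dictated by the case $j=2$ of the next lemma.

\begin{lem}\label{L:alg}
For every $j\in\Z$ one has
$$
R_j:=\cD_j-2c_j\langle g_j',g_j\rangle-2\alpha\,\cG_j\ge0.
$$
\end{lem}

\proof
We drop the index from $g_j$ and $m_j$, and put $a_j=\kappa w_j-\alpha(j+\kappa)$. Then
$$
R_j=a_j|g'|^2+2(\alpha\kappa m-c_j)\langle g',g\rangle
+\big[\kappa m^2-\alpha m(j+\kappa+2j\kappa^2)+2\alpha c_j\big]|g|^2.
$$

\noindent\textbf{Case $j=0$ or $j\ge2$.} Here $c_j=\alpha(a_j+\kappa m)$. Completing the square, we obtain
$$
R_j=a_j|g'-\alpha g|^2+l_jd_j|g|^2,
$$
where
$$
l_j=m-2j\kappa\alpha+\alpha^2,\qquad d_j=\kappa m-(j+\kappa)\alpha.
$$
For $j=0$ we have $a_0=\kappa(1-\alpha)>0$ and $l_0d_0=\kappa(1-\alpha^2)(1+\alpha)>0$. For $j\ge2$, (\ref{eq:alpha}) gives
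$$
d_j=(j-2)\big(\kappa(j+2)-\alpha\big)\ge0.
$$
Moreover $l_j\ge(j-\alpha)^2-1>0$ and $a_j=d_j+2\kappa(1+j\kappa)>0$.
\smallskip

\noindent\textbf{Case $j=\pm1$.} Since $m=c_j=0$, we have $R_j=a_j|g'|^2$. Both $a_1=(1+\kappa)(2\kappa-\alpha)$ and $a_{-1}=(1-\kappa)(2\kappa+\alpha)$ are positive.
\smallskip

\noindent\textbf{Case $j\le-2$.} Now $c_j=0$, $m>0$ and $j+\kappa+2j\kappa^2<0$. Also $a_j\ge\kappa w_j\ge\kappa(|j|-1)^2\ge\kappa$. Hence
$$
R_j\ge\kappa\big(|g'|^2+2\alpha m\langle g',g\rangle+m^2|g|^2\big)\ge0,
$$
because $\alpha<1$.
\qed

\begin{lem}\label{L:decay}
Let $f\in W^{2,2}(B_1,\C)$ satisfy (\ref{eq:dir}) almost everywhere. Then
$$
\int_{B_r}|D^2f|^2dx\le Cr^{2\alpha}\int_{B_1}|D^2f|^2dx\quad\textrm{for every }r\in(0,1).
$$
\end{lem}

\proof
Subtracting a constant we can assume that $f(0)=0$. Let $\cD$, $\cE$ and $\cG$ be the sums over $j\in\Z$ of $\cD_j$, $\cE_j$ and $\cG_j$. Since $m_{\pm1}=c_{\pm1}=0$, each of $\cD_j$, $|\cE_j|$, $|\cE_j'|$, $|\cG_j|$, $|\cG_j'|$ is at most $CN_j$. By Lemma \ref{L:norm}, the series for $\cE$ and $\cG$ converge in $W^{1,1}(-\infty,0)$. In particular $\cE(t)\to0$ as $t\to-\infty$, and
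\begin{equation}\label{eq:G1}
\int_{-1}^0|\cG|\,dt\le C\int_{B_1}|D^2f|^2dx.
\end{equation}

\noindent\textbf{Step 1: monotonicity.} From $\partial_z=\frac1{2z}(\partial_t-i\partial_\theta)$ and $\partial_{\bar z}=\frac1{2\bar z}(\partial_t+i\partial_\theta)$ we get
\begin{equation}\label{eq:PQ}
P=\frac12\sum_j\big(g_j'+(1+j)g_j\big)e^{i(j-1)\theta},\qquad
Q=\frac12\sum_j\big(g_j'+(1-j)g_j\big)e^{i(j+1)\theta}.
\end{equation}
Therefore, using $1-k=(1+k)\kappa$,
\begin{align*}
-iX&=\frac{1+k}2\sum_j\big((j+\kappa)g_j'-\kappa m_jg_j\big)e^{i(j-1)\theta},\\
Z-iY&=\frac{1+k}2\sum_j\big(g_j''-2j\kappa g_j'+m_jg_j\big)e^{i(j-1)\theta}.
\end{align*}
We integrate the second inequality of Lemma \ref{L:point} in $\theta$. By Parseval's identity and (\ref{eq:id}),
\begin{equation}\label{eq:ED}
\cE'\ge\cD\quad\textrm{almost everywhere.}
\end{equation}
Then Lemma \ref{L:alg} yields
$$
\cG'\ge\sum_j\big(\cD_j-2c_j\langle g_j',g_j\rangle\big)\ge2\alpha\,\cG.
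$$
So $e^{-2\alpha t}\cG(t)$ is nondecreasing, and (\ref{eq:G1}) gives
\begin{equation}\label{eq:up}
\cG(t)\le Ce^{2\alpha t}\int_{B_1}|D^2f|^2dx\quad\textrm{for }t\le-1.
\end{equation}

\noindent\textbf{Step 2: coercivity.} Let $j\ge2$. Since $w_j\ge(j+\kappa)^2$, we have $\cD_j\ge2\kappa(j+\kappa)m_j\langle g_j',g_j\rangle$. As $g_j\in W^{1,2}(-\infty,0)$, it follows that
$$
\int_{-\infty}^t\cD_j\,ds\ge\kappa(j+\kappa)m_j|g_j(t)|^2.
$$
On the other hand $2j\kappa-\alpha\le\kappa(2j-1)\le\kappa m_j$, because $\alpha>\kappa$ and $j\ge2$. Thus
$$
c_j|g_j(t)|^2\le\alpha\int_{-\infty}^t\cD_j\,ds.
$$
The same inequality is trivial for $j\le1$, where $c_j\le0$. Since $\cE(t)\ge\int_{-\infty}^t\cD\,ds$ by (\ref{eq:ED}), summing over $j$ we obtain
\begin{equation}\label{eq:low}
\cG(t)\ge(1-\alpha)\int_{-\infty}^t\cD\,ds.
\end{equation}

\noindent\textbf{Step 3: conclusion.} By (\ref{eq:PQ}),
$$
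\int_0^{2\pi}|P_\theta|^2d\theta=\frac\pi2\sum_j\big|(j-1)g_j'+m_jg_j\big|^2\le C\cD.
$$
The first inequality of Lemma \ref{L:point} then gives $\int_{B_r}|D^2f|^2dx\le C\int_{-\infty}^{\log r}\cD\,ds$. For $r\le e^{-1}$ the lemma follows from (\ref{eq:up}) and (\ref{eq:low}). For larger $r$ it is trivial.
\qed

\subsection{Proof of Theorem \ref{T:main}}

\textbf{Proof of (i).} If $w\in W^{1,2}_{\rm loc}$ satisfies $|w_{\bar z}|\le k|w_z|$ and $\eta$ is a smooth cut-off function, the identity $\|(\eta w)_z\|_2=\|(\eta w)_{\bar z}\|_2$ gives the Caccioppoli inequality
\begin{equation}\label{eq:Cac}
\|\eta\,Dw\|_2\le C\|w\,\nabla\eta\|_2.
\end{equation}
Translations and the scaling $f\mapsto R^{-1}f(R\,\cdot)$ preserve (\ref{eq:B}), so we can take $B_R=B_1$. By (\ref{eq:B}), the functions
$$
w(z)=\frac{f(z+he)-f(z)}h-\xi e\qquad(|e|=1,\ h>0\textrm{ small})
$$
satisfy $|w_{\bar z}|\le k|w_z|$. From (\ref{eq:Cac}) we infer that $f\in W^{2,2}_{\rm loc}$ and
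$$
\|D^2f\|_{L^2(B_{7/8})}\le C\|Df-\xi\|_{L^2(B_1)}.
$$
Letting $h\to0$ for a countable dense set of directions, we also obtain (\ref{eq:dir}) almost everywhere. We apply Lemma \ref{L:decay}, rescaled, in the discs $B_{1/8}(z_0)$ with $z_0\in B_{3/4}$. It gives
$$
\int_{B_r(z_0)}|D^2f|^2dx\le Cr^{2\alpha}\|Df-\xi\|^2_{L^2(B_1)}\quad\textrm{for }r\le1/8,
$$
and (\ref{eq:est}) follows from Morrey's theorem.
\medskip

\noindent\textbf{Proof of (ii).} Following \cite{A1}, let $f_0(z)=z^2|z|^{\alpha-1}$. Then
$$
(f_0)_z=\frac{3+\alpha}2\,r^\alpha e^{i\theta},\qquad (f_0)_{\bar z}=-\frac{1-\alpha}2\,r^\alpha e^{3i\theta}.
$$
Since $\frac{1-\alpha}{3+\alpha}=\frac k3$, the function $f_0$ solves (\ref{eq:B}) with $\cH(w)=-\frac k3\,w^2/\bar w$ and $\cH(0)=0$. This map is $k$-Lipschitz, because $|\cH_w|+|\cH_{\bar w}|=k$ away from the origin. Neither $f_0$ nor ${\rm Re}\,f_0=r^{1+\alpha}\cos2\theta$ is of class $C^{1,\alpha'}$ near $0$ if $\alpha'>\alpha$.
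\qed

\subsection{Proof of Theorem \ref{T:LL}}

We identify $\R^2$ with $\C$. As $K+1/K=2\frac{1+k^2}{1-k^2}$, condition (\ref{eq:LL}) is equivalent to
\begin{equation}\label{eq:Minty}
\big|(\xi-\A(\xi))-(\eta-\A(\eta))\big|\le k\,\big|(\xi+\A(\xi))-(\eta+\A(\eta))\big|.
\end{equation}
The field $\A$ is Lipschitz and strongly monotone, so $I+\A$ is a bijection of $\C$. By (\ref{eq:Minty}) the formula
$$
\cH\Big(\tfrac12\,\overline{(\xi+\A(\xi))}\Big)=\tfrac12\big(\xi-\A(\xi)\big)
$$
defines a $k$-Lipschitz map $\cH$. On a disc, let $v$ be the real function with $\nabla v=i\A(\nabla u)$, and put $f=u+iv$. Then
$$
2\overline{f_z}=\nabla u+\A(\nabla u),\qquad 2f_{\bar z}=\nabla u-\A(\nabla u),
$$
so $f$ solves (\ref{eq:B}). Since $Df$ is a Lipschitz function of $\nabla u$, with a constant depending only on $K$, the estimate follows from (\ref{eq:est}).

Conversely, if $\cH$ is $k$-Lipschitz then $w\mapsto\bar w+\cH(w)$ is a bijection of $\C$. The formula $\A(\bar w+\cH(w))=\bar w-\cH(w)$ defines a field satisfying (\ref{eq:Minty}). If $f=u+iv$ solves (\ref{eq:B}), then $\nabla u=\overline{f_z}+f_{\bar z}$ and $\A(\nabla u)=-i\nabla v$, which is divergence free. Taking $f=f_0$ proves optimality.
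\qed

\subsection{Proof of Corollaries \ref{C:Sch} and \ref{C:Liou}}

For Corollary \ref{C:Sch} we freeze the coefficients in the usual way. Here the constants may depend on all the data. We need the following iteration lemma \cite[Ch.~III, Lemma 2.1]{Gia}. Let $0<b<a$, and let $\phi\ge0$ be nondecreasing and such that
$$
\phi(r)\le A\big((r/R)^a+\varepsilon\big)\phi(R)+BR^b\quad\textrm{for }r\le R\le R_0.
$$
If $\varepsilon\le\varepsilon_0(A,a,b)$, then $\phi(r)\le C(A,a,b)\big(R_0^{-b}\phi(R_0)+B\big)r^b$.

Given $B_R=B_R(x_0)\Subset\Omega$, let $v\in u+W^{1,2}_0(B_R)$ solve ${\rm div}\,\A(x_0,\nabla v)=0$. Set
$$
I(r)=\int_{B_r}(1+|\nabla u|^2)\,dx,\qquad O(r)=\min_{\xi\in\R^2}\int_{B_r}|\nabla u-\xi|^2dx.
$$
Testing both equations with $u-v$ and using strong monotonicity, we get $\int_{B_R}|\nabla u-\nabla v|^2dx\le CR^{2\sigma}I(R)$. Theorem \ref{T:LL}, applied to $v$, then gives for $r\le R\le1$
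$$
I(r)\le C\big((r/R)^2+R^{2\sigma}\big)I(R),\qquad
O(r)\le C(r/R)^{2+2\alpha}O(R)+CR^{2\sigma}I(R).
$$
The iteration lemma yields first $I(r)\le Cr^{2-\sigma}$ and then $O(r)\le Cr^{2+\sigma}$, locally uniformly in $x_0$. By Campanato's characterization of H\"older spaces, $\nabla u$ is continuous. Hence $I(r)\le Cr^2$. A further application of the lemma gives $O(r)\le Cr^{2+2\sigma}$, that is, $\nabla u\in C^{0,\sigma}_{\rm loc}$.

For Corollary \ref{C:Liou} we apply (\ref{eq:Cac}) to $w=f-\cH(0)\bar z$, and find that $\|Df\|_{L^2(B_R)}=o(R^{1+\alpha})$ as $R\to\infty$. By (\ref{eq:est}), $Df$ is constant.
\qed

\subsection{Proof of Theorem \ref{T:ND}}

The left hand side of (\ref{eq:beta}) decreases from $+\infty$ to $0$ on $(0,1)$, so $\beta=\beta_K$ is well defined. Put $\Lambda=(K-1)^2/K$ and $\gamma=1+\beta$.

By (\ref{eq:ND}), at almost every point either $D^2u=0$, or the eigenvalues of $D^2u$ have opposite signs and the ratio of their moduli lies in $[1/K,K]$. Hence
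\begin{equation}\label{eq:qr}
(\Delta u)^2\le-\Lambda\det D^2u,\qquad|D^2u|^2\le-(\Lambda+2)\det D^2u.
\end{equation}
By Morrey's theorem it suffices to prove that $\int_{B_r}|D^2u|^2dx\le Cr^{2\beta}\int_{B_1}|D^2u|^2dx$ when $u\in W^{2,2}(B_1)$ and $u(0)=0$. Let $g$ be the Emden-Fowler transform of $u$, and set
$$
\rho_j=g_j''+2g_j'-m_jg_j,\qquad
\cJ_j=-\frac12|g_j'|^2+m_j\langle g_j',g_j\rangle+\frac{m_j}2|g_j|^2.
$$
By Lemma \ref{L:norm}, $\cJ=\sum_j\cJ_j$ converges in $W^{1,1}(-\infty,0)$. We have
$$
\cJ_j'=j^2|g_j'|^2-\langle g_j''+g_j',\,g_j'-m_jg_j\rangle.
$$
Thus (\ref{eq:hess}) and (\ref{eq:qr}) give
\begin{equation}\label{eq:J}
\cJ(t)=-\frac1{2\pi}\int_{B_r}\det D^2u\,dx,\qquad\Lambda\cJ'\ge\sum_j|\rho_j|^2.
\end{equation}

\noindent\textbf{Step 1: monotonicity.} If $|j|\le1$, then $\cJ_j\le0$. If $|j|\ge2$, put $y=e^{-\beta t}g_j$, $m=m_j$ and $\mu=j^2-\gamma^2>0$. Then
\begin{align*}
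e^{-\beta t}\rho_j&=y''+2\gamma y'-\mu y,\\
e^{-2\beta t}\cJ_j&=-\frac12|y'|^2+(m-\beta)\langle y',y\rangle+\frac12\big(m(1+2\beta)-\beta^2\big)|y|^2.
\end{align*}
Expanding the square we obtain
\begin{equation}\label{eq:S}
\begin{split}
e^{-2\beta t}\big(|\rho_j|^2-2\beta\Lambda\cJ_j\big)=S_j'&+|y''|^2+(4\gamma^2+2\mu+\beta\Lambda)|y'|^2\\
&+\big[\mu^2-\beta\Lambda\big(m(1+2\beta)-\beta^2\big)\big]|y|^2,
\end{split}
\end{equation}
where
$$
S_j=2\gamma|y'|^2-2\mu\langle y',y\rangle-\big(2\gamma\mu+\beta\Lambda(m-\beta)\big)|y|^2.
$$
We have $\mu=m-2\beta-\beta^2$. Both $\mu$ and $\mu/(m(1+2\beta)-\beta^2)$ are positive and increasing in $m\ge3$. The square bracket in (\ref{eq:S}) vanishes for $m=3$ by (\ref{eq:beta}), so it is nonnegative for all $|j|\ge2$. Moreover $|S_j|+|S_j'|\le Ce^{-2\beta t}N_j$. By (\ref{eq:J}) and (\ref{eq:S}), the function
$$
\Theta(t)=\Lambda e^{-2\beta t}\cJ(t)-\sum_{|j|\ge2}S_j(t)
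$$
is nondecreasing. In particular, $\Theta(t)\le\int_{-1}^0|\Theta|\,ds\le C\int_{B_1}|D^2u|^2dx$ for $t\le-1$.
\medskip

\noindent\textbf{Step 2: coercivity.} Let $n=|j|\ge2$, $q=g_j'+(1-n)g_j$ and $\tilde q=e^{-\beta t}q=y'-(n-\gamma)y$. Substituting for $y'$ in $S_j$ and dropping negative terms, we get
$$
S_j\le2\gamma|\tilde q|^2-2(n-\gamma)^2\langle\tilde q,y\rangle-2n(n-\gamma)^2|y|^2\le\frac{(n+\gamma)^2}{2n}|\tilde q|^2.
$$
On the other hand $\rho_j=q'+(n+1)q$, so that $|\rho_j|^2\ge2(n+1)(|q|^2)'$. Since $q\in W^{1,2}(-\infty,0)$, this gives
$$
\int_{-\infty}^t|\rho_j|^2ds\ge2(n+1)|q(t)|^2.
$$
Now $\frac{(n+\gamma)^2}{4n(n+1)}\le\frac23$, because $n\ge2$ and $\gamma<2$. By (\ref{eq:J}) we infer that
$$
\sum_{|j|\ge2}S_j\le\frac23\Lambda e^{-2\beta t}\cJ,\qquad\textrm{that is,}\qquad\Theta\ge\frac13\Lambda e^{-2\beta t}\cJ.
$$
Together with Step 1, (\ref{eq:qr}) and (\ref{eq:J}), this proves the required decay.
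\medskip

\noindent\textbf{Step 3: large $K$.} From (\ref{eq:beta}) we have $\beta_K\to0$ and $\Lambda\beta_K=3+O(\beta_K)$. Hence $\beta_K=3/K+O(K^{-2})$. For the upper bound we use the equation of Gilbarg and Serrin \cite{GS}, as in \cite{BK}. Let $b\in(0,1)$ satisfy $Kb(1+b)=3-b$. The function $u=r^{1+b}\cos2\theta$ belongs to $W^{2,2}_{\rm loc}$ and solves
$$
Ku_{rr}+\frac{u_r}r+\frac{u_{\theta\theta}}{r^2}=0,
$$
which is of the form (\ref{eq:ND}). So the optimal exponent lies between $\beta_K$ and $b<3/K$.
\qed

\end{document}
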